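\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Hbf}{\mathbf H}
\newcommand{\Xbf}{\mathbf X}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Rc}{\mathcal R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ybf}{\mathbf y}
\newcommand{\eps}{\epsilon}
\newcommand{\dee}{\,\mathrm d}
\newcommand{\norm}[1]{\left\| #1\right\|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
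\newtheorem{system}{System}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Almost-sure fast dynamo action by the stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equations on $\T^3$, at any fixed viscosity, driven by a white-in-time force that has three components, a power-law spectrum, and no dependence on the vertical coordinate. We prove that the resulting flow is a fast dynamo with probability one. That is, for every sufficiently small magnetic diffusivity, typical solutions of the induction equation grow exponentially almost surely, at a rate bounded below independently of the diffusivity. In the limit of vanishing diffusivity the rate is at least half the Lyapunov exponent of the Lagrangian flow. The fast dynamos in the literature are velocity fields constructed for the purpose, whereas here the velocity is produced by the fluid equations and no parameter is tuned. The proof converts a second-moment estimate into an almost-sure lower bound.
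\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

The magnetic fields of planets, stars and galaxies are believed to be generated by the motion of conducting fluids (see e.g.\ \cite{CG,AK}). A weak magnetic field $B_t$ carried by an incompressible velocity field $u_t$ obeys the induction equation
\begin{equation}\label{eq:ind}
\partial_t B_t+u_t\cdot\nabla B_t-B_t\cdot\nabla u_t=\kappa\Delta B_t,\qquad \operatorname{div}B_t=0,
\end{equation}
where $\kappa>0$ is the magnetic diffusivity. The flow is a \emph{fast dynamo} if \eqref{eq:ind} has solutions that grow exponentially at a rate bounded away from zero as $\kappa\to0$. A long-standing expectation, going back to Zeldovich and his school \cite{ZRMS}, is that a randomly stirred fluid has this property. We prove it for solutions of
\begin{equation}\label{eq:NS}
\partial_t u_t+u_t\cdot\nabla u_t+\nabla p_t=\nu\Delta u_t+\xi_t,\qquad \operatorname{div}u_t=0
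\end{equation}
on $\T^3$, where the force $\xi$ is white in time and independent of the vertical coordinate. Informally (the precise statement is Theorem \ref{thm:main}), we show that almost surely
\begin{equation}\label{eq:informal}
\liminf_{t\to\infty}\frac1t\log\norm{B_t}_{L^2}\ \ge\ \frac{\lambda_1}{2}-o(1)\qquad\text{as }\kappa\to0,
\end{equation}
where $\lambda_1>0$ is the Lyapunov exponent of the fluid particles.

For $\kappa=0$ the field is pushed forward by the flow map, and growth is a matter of stretching alone. For $\kappa>0$ stretching is not enough. After a time of order $\log(1/\kappa)$, diffusion averages the field over exponentially many folded strands, and these may cancel. For planar flows they always do, by Zeldovich's anti-dynamo theorem \cite{CG}.

Our setting is based on the work of Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} on passive scalars. Following \cite{DKK}, they obtain almost-sure mixing from a second moment. This moment is an average over pairs of particles, and they control the pairs near the diagonal through the Lyapunov exponent. Our argument also involves a second moment, and we use their estimates on the Lagrangian flow to bound the cancellations in \eqref{eq:ind}.

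\subsection{The fluid model}

Write points of $\T^3=(\R/2\pi\Z)^3$ as $(x,z)\in\T^2\times\T$. For $j\in\Z^2\setminus\{0\}$, let $\{e_j\}$ be the real Fourier basis of mean-zero, divergence-free vector fields on $\T^2$, and let $\{\tilde e_j\}$ be the real Fourier basis of mean-zero functions. The horizontal and vertical parts of the force $\xi$ are
\[
Q\dot W_t=\sum_j q_je_j\dot W^j_t,\qquad \tilde Q\dot\beta_t=\sum_j\tilde q_j\tilde e_j\dot\beta^j_t,
\]
where the $W^j,\beta^j$ are independent Brownian motions generating a filtration $(\mathcal F_t)$. We impose the condition of \cite{BBPS} on both parts.

\begin{assumption}\label{a:noise}
For some $\alpha>5$ we have $|q_j|\approx|j|^{-\alpha}$ and $|\tilde q_j|\approx|j|^{-\alpha}$.
\end{assumption}

For initial data independent of $z$, the solution of \eqref{eq:NS} has the form $u_t=(v_t(x),\theta_t(x))$, with $v_t$ horizontal and $\theta_t$ vertical. These satisfy the following system.

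\begin{system}[Navier--Stokes with vertically invariant forcing]\label{sys}
For a fixed viscosity $\nu>0$,
\[
\begin{cases}
\partial_tv_t+v_t\cdot\nabla v_t+\nabla p_t=\nu\Delta v_t+Q\dot W_t,\qquad\operatorname{div}v_t=0,\\
\partial_t\theta_t+v_t\cdot\nabla\theta_t=\nu\Delta\theta_t+\tilde Q\dot\beta_t .
\end{cases}
\]
\end{system}

Fix $\sigma>4$ in $(\alpha-2,\alpha-1)$, and let $\Hbf$ be the space of mean-zero, divergence-free fields in $H^\sigma(\T^2)$. Vertical velocities are always taken to have mean zero. The next statement is standard (see Section \ref{sec:moments}).

\begin{proposition}\label{prop:WP}
System \ref{sys} is globally well posed in $\Hbf\times H^3$ and defines a Markov process with a unique stationary measure $\mu$.
\end{proposition}

Let $\phi^t$ be the flow of $(v_t)$ on $\T^2$. By \cite{BBPS18}, the exponent $\lambda_1=\lim t^{-1}\log|D_x\phi^t|$ is almost surely constant and strictly positive.

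\subsection{Main results and discussion}

Let $\hat B(x,k)$ denote the $k$-th Fourier coefficient of $B(x,z)$ in $z$.

\begin{theorem}\label{thm:main}
Let $(u_t)$ solve System \ref{sys} under Assumption \ref{a:noise}, with any $\nu>0$. For every $\eta>0$ there is $\kappa_0>0$ such that the following holds for each $\kappa\in(0,\kappa_0)$ and $\mu$-almost every $u_0$. Let $B_0\in L^2(\T^3)$ be divergence free, with $\hat B_0(\cdot,k)\not\equiv0$ for some integer $k$ satisfying
\begin{equation}\label{eq:k}
\kappa^{-1/10}\le k\le2\kappa^{-1/10}.
\end{equation}
Then, with probability one, the solution of \eqref{eq:ind} satisfies
\[
\liminf_{t\to\infty}\frac1t\log\norm{B_t}_{L^2}\ge\frac{\lambda_1}2-\eta .
\]
\end{theorem}

The admissible $B_0$ form an open and dense set. One smooth initial field can be used for all $\kappa$.

\begin{corollary}\label{cor}
System \ref{sys} is almost surely a fast dynamo. For example, if $B_0=\sum_{k\ge1}e^{-k}(\cos kz,0,0)$, then \eqref{eq:informal} holds almost surely for each small $\kappa$ and $\mu$-almost every $u_0$.
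\end{corollary}

Smooth fast dynamos must have chaotic particle trajectories, by results of Vishik \cite{Vishik} and Klapper and Young \cite{KY}. Their existence on $\T^3$ was settled only recently. Coti Zelati, Sorella and Villringer constructed a Lipschitz time-periodic example \cite{CSV1} and then a smooth autonomous one \cite{CSV2}. Rowan \cite{Rowan} gave a smooth random example, refreshed independently on successive time blocks, by following the expected logarithm of a few special Fourier modes. In each of these works the velocity is designed to make \eqref{eq:ind} tractable.

For random flows given in advance, the rigorous results we know of concern either moments of $B_t$ for white-in-time velocities, following Kazantsev \cite{Kaz,BR}, or the ideal case $\kappa=0$ \cite{CN}. Growth of moments does not imply almost-sure growth, since moments can be dominated by rare realizations. For linear equations driven by stochastic Navier--Stokes, the closest work is by Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY}. They bound the top Lyapunov exponents of the advection-diffusion and linearized Navier--Stokes equations from below by $-C\kappa^{-q}$, $q>3$, and they list the fast dynamo problem among the open questions that motivate them. To our knowledge, Theorem \ref{thm:main} is the first proof of almost-sure fast dynamo action for the stochastically forced Navier--Stokes equations.

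\begin{remark}[Vertically invariant flows]
Flows with three components that depend on two coordinates are the standard setting for numerical work on fast dynamos \cite{GP,Otani}. Dynamo action by Navier--Stokes flows of this form was studied numerically in \cite{SA}. The idea that vertical shear shifts the phases of folded strands, and so prevents their cancellation, is the stretch-fold-shear mechanism of Bayly and Childress \cite{BC}. In our setting the phases are random, and the factor $1/2$ comes from square-root cancellation.
\end{remark}

\begin{remark}[Scope]
We do not treat forces that depend on $z$, nor the feedback of $B_t$ on the fluid. As in \cite{BBPS}, the velocity is $C^r$ in space for any prescribed $r$ once $\alpha$ is large, but it is not $C^\infty$. We do not claim that $\lambda_1/2$ is sharp.
\end{remark}

\section{Outline of the proof}

\subsection{Reduction to one vertical wavenumber}

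Fix $k$ as in \eqref{eq:k}, and write the horizontal part of $\hat B_t(\cdot,k)$ as $e^{-\kappa k^2t}b_t$. Then $b_t:\T^2\to\C^2$ solves the closed equation
\begin{equation}\label{eq:b}
\partial_tb_t+v_t\cdot\nabla b_t-(\nabla v_t)b_t+ik\theta_tb_t=\kappa\Delta b_t .
\end{equation}
Since $B_0$ is divergence free and $k\ne0$, the hypothesis of Theorem \ref{thm:main} gives $b_0\ne0$. Since $\kappa k^2\to0$, it suffices to prove growth for \eqref{eq:b}.

Normalize Lebesgue measure to have mass one, and write $\norm\cdot$ for the $L^2$ norm. For a fixed realization of $v$, let $\mm$ be the law of the diffusion
\begin{equation}\label{eq:X}
\mathrm dX_t=v_t(X_t)\dee t+\sqrt{2\kappa}\dee w_t
\end{equation}
with $X_0$ uniformly distributed. Each $X_t$ is then uniform as well. Let $M_{s,t}(X)\in SL_2(\R)$ solve $\partial_tM_{s,t}=\nabla v_t(X_t)M_{s,t}$ with $M_{s,s}=\mathrm{Id}$. The Feynman--Kac formula expresses $b_t$ as a conditional expectation:
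\begin{equation}\label{eq:FK}
b_t(x)=\mm\Big[\,e^{-ik\int_0^t\theta_s(X_s)\dee s}\,M_{0,t}(X)\,b_0(X_0)\ \Big|\ X_t=x\Big].
\end{equation}
We define the maximal stretching $I$, the \emph{deficit} $D$ and the \emph{roughness} $\rho$ by
\[
I_{s,t}=\int_s^t\norm{\nabla v_r}_{L^\infty}\dee r,\qquad
D_{s,t}=I_{s,t}-\log\frac{\norm{b_t}}{\norm{b_s}},\qquad
\rho_t=\log\frac{\norm{b_t}_{C^1}}{\norm{b_t}} .
\]
All three are nonnegative, and $I$ and $D$ are additive over adjacent intervals.

\subsection{Growth via the two-point motion}

Fix a large integer $m\ge2$, and set
\begin{equation}\label{eq:param}
\begin{gathered}
\ell=\log(1/\kappa),\qquad \bar\alpha=\alpha+10,\qquad \delta=\kappa^{1/(20\bar\alpha)},\qquad G=\delta^{-1/20},\\
L=c_*\ell,\qquad T=mL,\qquad \eps=\frac{\min(1,\lambda_1)}{20m},\qquad P=3m+3 .
\end{gathered}
\end{equation}
The constant $c_*\in(0,1]$ is fixed in Section \ref{sec:moments} and does not depend on $m$ or $\kappa$. Note that $\delta\ge\kappa^{1/300}$ and $G\le\kappa^{-1/6000}$.

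Let $\Xbf$ be the set of $(v,\theta)\in\Hbf\times H^3$ with $v\in H^s$ for all $s<\alpha-1$. By parabolic smoothing, $\mu(\Xbf)=1$. Our main estimate is the following.

\begin{proposition}\label{prop:block}
There is a constant $C$, independent of $m$, with the following property. Let $\kappa$ be sufficiently small depending on $m$, and let $u_0\in\Xbf$ and $b_0\in C^1\setminus\{0\}$ be deterministic. Then $\log\norm{b_{jT}}$ is integrable for every $j$, and
\[
\liminf_{j\to\infty}\E\log\frac{\norm{b_{(j+1)T}}}{\norm{b_{jT}}}\ge\Big(\frac{\lambda_1}2-\frac Cm\Big)T .
\]
\end{proposition}

Here is the idea. Given $v$, the field $\theta$ is Gaussian. Since $k$ is large, we can extract from $k\theta$ a family of small independent Gaussian phases, one for each ball of radius $\delta$ at each of the times $L,2L,\dots,(m-1)L$. We average $\norm{b_T}^2$ over these phases only. By \eqref{eq:FK}, the result is an integral over pairs of trajectories. Bessel's inequality bounds it from below by the contribution of pairs that visit the same balls, and allows us to keep only those sequences of balls along which the stretching is typical.

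Such pairs stay near the diagonal, where hyperbolicity forces them to be so close that they cannot cancel. There are about $e^{\lambda_1T}$ typical sequences. Each has probability about $e^{-\lambda_1T}$ and stretches the field by about $e^{\lambda_1T}$. Hence the second moment is at least about $e^{\lambda_1T}$.

In \cite{BBPS}, Chebyshev's inequality converts the second moment into an almost-sure upper bound. A lower bound needs a different tool. Because our phases are small, $b_T$ is close to a polynomial of bounded degree in them. We show in Section \ref{sec:gauss} that its typical size is then comparable with its root mean square.

\subsection{A drift condition for the roughness}

Starting this argument from a given field costs a factor $e^{-C(\ell+\rho)}$. We therefore have to keep $b_t/\norm{b_t}$ from escaping to high frequencies. We must also bound the loss on blocks where the flow is atypical. Let $\Gc_t$ be the $\sigma$-algebra generated by the \emph{whole} path of $W$ and by $\beta$ up to time $t$.

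\begin{proposition}\label{prop:drift}
In the setting of Proposition \ref{prop:block}, each $D_{iL,(i+1)L}$ is integrable, and
\[
\limsup_{i\to\infty}\Big(\norm{\rho_{iL}}_{L^4(\Omega)}+\norm{\E\big[D_{iL,(i+1)L}\,\big|\,\Gc_{iL}\big]}_{L^2(\Omega)}\Big)\le C\ell,
\]
with $C$ independent of $m$.
\end{proposition}

The mechanism is that nondegenerate noise returns high frequencies to low ones at a polynomial cost. This is the high-frequency stochastic instability of \cite{HPRY}, although our implementation differs from theirs. The total cost $C\ell$ per block is small compared with $T$ when $m$ is large.

\subsection{Notation}

Constants $C$, and those implicit in $\lesssim$, depend only on $\nu$ and the noise coefficients, unless a subscript shows further dependence. We always assume that $\kappa$ is small depending on $m$. In particular $1\le L\le T\le G$. An estimate on a time interval holds \emph{eventually} if it holds once the interval starts late enough, depending on $\kappa$, $m$ and the initial data. We write $|\cdot|$ for Euclidean and operator norms, and $d$ for the distance on $\T^2$.

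\section{Preliminaries, Lagrangian stretching and pathwise estimates}

\subsection{Moment bounds}\label{sec:moments}

\begin{proposition}\label{prop:mom}
Let $u_0\in\Xbf$, $p\ge1$, $S\ge1$ and $s<\alpha$. The following expectations are finite for all $t$, and the bounds hold for all large $t$:
\begin{gather}
\E\sup_{[t,t+1]}\big(\norm v_{\Hbf}+\norm\theta_{H^3}\big)^p\le C_p,\qquad
\E\int_t^{t+1}\norm{v_r}_{H^s}^2\dee r\le C_s,\label{eq:mom}\\
\E\exp(pI_{t,t+S})\le C_pe^{C_pS}.\label{eq:exp}
\end{gather}
Moreover, for every $R$,
\begin{equation}\label{eq:unif}
\lim_{t\to\infty}\ \sup_{\norm{v_0}_\Hbf\le R,\ x\in\T^2,\ |e|=1}\E\Big|\frac1t\log|D_x\phi^te|-\lambda_1\Big|=0 .
\end{equation}
\end{proposition}

\begin{proof}
We quote two facts from \cite{BBPS}. The first is \cite[Lemma 3.7 and Remark 3.9]{BBPS}. Let $V(v)=(1+\norm v_\Hbf^2)^p\exp(c\norm{\operatorname{curl}v}^2)$ with $c>0$ small. Then
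\[
\E\Big[e^{pI_{0,1}}\sup_{[0,1]}V(v_t)\Big]\le C_pV(v_0),\qquad \E V(v_1)\le\tfrac12V(v_0)+C_p .
\]
Iterating gives \eqref{eq:exp} and the first bound on $v$. These estimates hold for $\sigma$ arbitrarily close to $\alpha-1$, so the $H^\sigma$ energy inequality gives the second bound on $v$.

The second fact is \cite[Proposition 2.11 and Lemma 5.8]{BBPS}. For small $|p|$, the quantity $t^{-1}\log\E|D_x\phi^te|^p$ converges, uniformly over the set in \eqref{eq:unif}, to a limit of the form $\lambda_1p+o(p)$. Chebyshev's inequality with both signs of $p$ gives uniform convergence in probability. Since $|\log|D_x\phi^te||\le I_{0,t}$ and $I_{0,t}/t$ is uniformly bounded in $L^2(\Omega)$, we obtain \eqref{eq:unif}.

For $\theta$, the transport term drops out of the $L^2$ energy identity, which therefore bounds all moments of $\norm{\theta_t}$. The commutator estimate and interpolation give
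\[
|\langle v\cdot\nabla\theta,\theta\rangle_{H^3}|\lesssim\norm v_{H^3}\norm\theta_{H^3}^2\lesssim\norm v_{H^3}\norm\theta^{1/2}\norm\theta_{H^4}^{3/2}.
\]
The bound on $\theta$ follows from Young's inequality, It\^o's formula in $H^3$ and the Burkholder--Davis--Gundy inequality.
\end{proof}

Proposition \ref{prop:WP} is classical for $v$ \cite{KS}. The estimates just given yield well-posedness of the linear equation for $\theta$, and tightness. The stationary measure is unique because two solutions $\theta$ with the same $v$ and $\beta$ approach each other in $L^2$.

We now fix $c_*$. Let $p_*=7200\bar\alpha$, so that $G^{-p_*}=\kappa^{18}$. Put $c_*=\min(1,1/C_{p_*})$, with $C_{p_*}$ from \eqref{eq:exp}. Then eventually
\begin{equation}\label{eq:Itail}
\E e^{p_*I_{t,t+L}}\le C\kappa^{-1},\qquad \PP\big(e^{I_{t,t+L}}>G\big)\le C\kappa^{17}.
\end{equation}
A \emph{block} is a time interval $J$ of length $L$ or $T$. For each block we set
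\[
\Nc=1+\sup_J\big(\norm v_{C^2}+\norm\theta_{C^1}\big),\qquad K=1+\norm v_{L^2(J;H^{\alpha-1/(P+6)})}.
\]
By \eqref{eq:mom}, eventually
\begin{equation}\label{eq:NK}
\norm\Nc_{L^p(\Omega)}\le C_pT,\qquad \E K^2\le C_mT,\qquad \norm{\log\Nc}_{L^4(\Omega)}+\norm{\log K}_{L^4(\Omega)}\le\ell .
\end{equation}

\subsection{Stretching along diffusing trajectories}

\begin{definition}
Let $e\in\C^2$ be a unit vector. For a path $X$ on $[t,t+T]$, write $M_i=M_{t+iL,\,t+(i+1)L}(X)$. We call $X$ \emph{regular for $e$} if
\[
|M_i|\le e^{(\lambda_1+\eps)L}\quad(0\le i<m),\qquad |M_{m-1}\cdots M_0\,e|\ge e^{(\lambda_1-\eps)T}.
\]
\end{definition}

\begin{lemma}\label{lem:regular}
Let $X$ solve \eqref{eq:X} on $[t,t+T]$, where $(v_t,X_t,e)$ is independent of the increments of $W$ and $w$ after time $t$. Then eventually the probability, over all the randomness, that $X$ is not regular for $e$ is at most $\eps^2$.
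\end{lemma}

\begin{proof}
Let $\gamma>0$. Choose $R$ so that $\PP(\norm{v_s}_\Hbf>R)\le\gamma^2$ for large $s$. Then choose $t_1\ge1$ so that the supremum in \eqref{eq:unif} at time $t_1$ is at most $\gamma$.

On an interval $[s,s+t_1]$, Gr\"onwall's inequality shows that $X$ stays within $\sqrt{2\kappa}\,e^{I_{s,s+t_1}}\sup|w_\cdot-w_s|$ of the fluid trajectory with the same starting point. The logarithmic stretchings along the two paths are bounded by $I_{s,s+t_1}$. Their difference tends to zero in probability as $\kappa\to0$, uniformly for $\norm{v_s}_\Hbf\le R$. Let $e'$ be a real unit vector determined at time $s$. We use the Markov property on $\{\norm{v_s}_\Hbf\le R\}$ and Cauchy--Schwarz on its complement to get, for small $\kappa$,
\[
\E\big|\log|M_{s,s+t_1}e'|-\lambda_1t_1\big|\le C\gamma t_1 .
\]
Logarithmic stretching is additive when the direction is transported. Therefore, for $S\ge t_1$,
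\[
\E\big|\log|M_{s,s+S}e'|-\lambda_1S\big|\le C\gamma S+Ct_1 .
\]
Apply this with $S=L$ to the two coordinate vectors. Apply it with $S=T$ to the direction of the larger of $\operatorname{Re}e$ and $\operatorname{Im}e$. The lemma follows from Markov's inequality, taking $\gamma$ small depending on $m$ and then $\kappa$ small.
\end{proof}

\subsection{Pathwise estimates}

The next lemma is a form of the logarithmic convexity argument of Agmon and Nirenberg \cite{AN}.

\begin{lemma}\label{lem:path}
A nonzero $L^2$ solution of \eqref{eq:b} is nonzero and $C^1$ at all positive times. On a block $[0,S]$, for $0<\tau\le S$,
\begin{align}
D_{0,S}&\le CS^2e^{2I_{0,S}}\big(\tau^{-1}D_{0,\tau}+k^2\Nc^2\big),\label{eq:Dpath}\\
\rho_S&\le C\big(\ell+I_{0,S}+\log\Nc+\log(1+D_{0,S})\big).\label{eq:rhopath}
\end{align}
\end{lemma}

\begin{proof}
Let $\Lambda=\norm{\nabla b}^2/\norm b^2$ and $r=(-\Delta-\Lambda)b/\norm b$. The energy identity gives
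\[
\kappa\Lambda\le\partial_tD_{0,t}\le\kappa\Lambda+2\norm{\nabla v}_{L^\infty}.
\]
The zeroth-order coefficient in \eqref{eq:b} is bounded by $2k\Nc$. Integrating the transport term by parts, we find
\[
\tfrac12\Lambda'\le-\kappa\norm r^2+\norm{\nabla v}_{L^\infty}\Lambda+2k\Nc\norm r .
\]
Hence $(\kappa\Lambda)'\le2\norm{\nabla v}_{L^\infty}\kappa\Lambda+2k^2\Nc^2$. This prevents $D$ from blowing up, so $b$ never vanishes. There is a time in $[0,\tau]$ at which $\kappa\Lambda\le D_{0,\tau}/\tau$. Gr\"onwall's inequality from that time gives \eqref{eq:Dpath}.

Similarly, $\kappa\Lambda\le2D_{0,S}$ at some time in $[S-1,S-\frac12]$. Therefore, on $[S-\frac12,S]$,
\[
\partial_tD_{0,t}\le H:=Ce^{2I_{0,S}}(D_{0,S}+k^2\Nc^2).
\]
With $h=\kappa/H$ we get $\norm{b_{S-h}}\le e\norm{b_S}$. After rescaling time by $h$ and space by $\sqrt{\kappa h}$, equation \eqref{eq:b} is the heat equation with lower-order coefficients bounded by one. The interior gradient estimate gives $\norm{b_S}_{C^1}\lesssim(\kappa h)^{-1}\norm{b_{S-h}}$. This proves \eqref{eq:rhopath}, and the same interior estimate gives the $C^1$ regularity.
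\end{proof}

\section{From second moments to logarithms}\label{sec:gauss}

Let $g$ be a standard (isonormal) Gaussian process on a real separable Hilbert space $\mathcal H$. Let $(\mathcal X,\pi_0)$ be a probability space, and let $Y:\mathcal X\to\mathcal H$ satisfy $|Y|\le a$. Let $\mathcal P$ be a linear map of norm at most one from $L^2(\pi_0)$ to a complex Hilbert space. We study
\begin{equation}\label{eq:F}
F(g)=\mathcal P\big(e^{-ig(Y)}\big),\qquad U=-\log\norm{F(g)}\ge0 .
\end{equation}
In this section $\norm\cdot_p$ denotes the $L^p$ norm with respect to $g$. The following lemma is a dimension-free Remez inequality in the spirit of \cite{CW,NSV}. Its proof uses the Gaussian rotation of Maurey and Pisier \cite{Pisier}.

\begin{lemma}\label{lem:gauss}
There is an absolute constant $C$ for which the following hold.
\begin{itemize}
\item[(a)] If $\PP(U\le t_0)\ge p>0$ and $\Upsilon\ge C/p$, then
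\[
\norm U_2\le t_0+\frac Cp\Big(1+\frac{t_0+a^2e^{2\Upsilon}}\Upsilon\Big).
\]
\item[(b)] For each integer $N\ge1$ there are $a_N>0$ and $C_N$ such that, if $a\le a_N$ and $\norm F_2\ge a^N$, then $\norm U_2\le-\log\norm F_2+C_N$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $g'$ be an independent copy of $g$, and let $U'=-\log\norm{F(g')}$. Define
\[
\Phi(s)=\mathcal P\big(\exp[-ig(Y)\cos s-ig'(Y)\sin s]\big).
\]
Almost surely, $\Phi$ is entire and $2\pi$-periodic. For real $s$ it has norm at most one and the same law as $F(g)$. For complex $s$,
\[
\E\norm{\Phi(s)}^2\le\exp\big(2a^2\sinh^2(\operatorname{Im}s)\big).
\]
Set $Z=\log^+\sup_{|\operatorname{Im}s|\le\Upsilon}\norm{\Phi(s)}$. The mean value inequality on unit discs gives $\E e^{2Z}\lesssim\Upsilon\exp(4a^2e^{2\Upsilon})$. Hence $\norm Z_2\lesssim\Upsilon+a^2e^{2\Upsilon}$.

Suppose that $\Phi\not\equiv0$, and write $\max_\R\norm\Phi=\norm{\Phi(s_0)}=e^{-x}$. Then $x\le U\wedge U'$. The scalar function $\varphi(s)=e^{2x}\langle\Phi(s_0+s),\Phi(s_0)\rangle$ satisfies $\varphi(0)=1$. It is bounded by $1$ on $\R$ and by $e^{x+Z}$ on the strip. By the three lines theorem,
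\[
\log|\varphi|\le\omega:=4\pi(x+Z)/\Upsilon\qquad\text{on the disc }|s|\le4\pi .
\]
So $\omega-\log|\varphi|$ is nonnegative and superharmonic on this disc, with value $\omega$ at the center. By the Riesz decomposition and Harnack's inequality, its norm in $L^2(-\pi,\pi)$ is at most $C\omega$. It follows that
\[
\Big(\frac1{2\pi}\int_0^{2\pi}\log^2\norm{\Phi(s)}\dee s\Big)^{1/2}\le x+\frac{C(x+Z)}\Upsilon .
\]
Truncate at a level $R<\infty$ and take the $L^2$ norm in $(g,g')$. With $y=\norm{U\wedge R}_2$ and $y'=\norm{U\wedge U'\wedge R}_2\le y$, we obtain
\begin{equation}\label{eq:yy}
y-y'\le C(y+\norm Z_2)/\Upsilon .
\end{equation}
(The truncated inequality is trivial when $\Phi\equiv0$.)

On the other hand, $\PP(U\wedge U'>t)=\PP(U>t)^2$, and $\PP(U>t)\le1-p$ for $t\ge t_0$. Integrating against $2t\dee t$ gives $y'^2\le(1-p)y^2+pt_0^2$. If $y>t_0$, this yields $y-y'\ge p(y-t_0)/2$. For $\Upsilon\ge C/p$ we can combine this with \eqref{eq:yy} to get $y-t_0\lesssim(t_0+\norm Z_2)/(p\Upsilon)$. Now let $R\to\infty$.

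(b) Replace the exponential in \eqref{eq:F} by its Taylor polynomial of degree $N$, and call the result $F_N$. Then
\[
\norm{F-F_N}_2\le C_Na^{N+1}\le C_Na\norm F_2 .
\]
Gaussian hypercontractivity \cite[Chapter 5]{Janson}, applied to each coordinate and combined with Minkowski's inequality, gives $\norm{F_N}_4\le3^{N/2}\norm{F_N}_2$. By the Paley--Zygmund inequality, $\norm{F_N(g)}\ge\frac12\norm{F_N}_2$ with probability at least $\frac9{16}9^{-N}$. For small $a$, Chebyshev's inequality then shows that $\norm{F(g)}\ge\frac14\norm F_2$ with probability at least $p=\frac129^{-N}$. Apply (a) with $\Upsilon=\log(1/a)$ and $t_0=\log(4/\norm F_2)\le N\Upsilon+\log4$.
\end{proof}

\section{Localized phases and the Wiener chaos expansion}\label{sec:chaos}

In Sections \ref{sec:chaos}--\ref{sec:block} we consider one block at a time and shift time so that it is $[0,S]$. We condition on the $\sigma$-algebra $\Gc$ associated with its initial time. Then $v$ is known on the whole block, while the increments of $\beta$ form a standard Gaussian process on $\mathcal H=L^2(0,S;\ell^2)$.

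Let $f$ be the field $b$ at the start of the block, normalized so that $\norm f=1$. Let $\rho=\log\norm f_{C^1}$. Let $x_0$ be a measurably chosen maximum point of $|f|$, so that $|f(x_0)|\ge1$.

\subsection{Extracting phases from the vertical noise}

Fix a nonnegative $\zeta\in C_c^\infty(0,1)$ with integral one. Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals one on $[0,2]$ and vanishes on $[3,\infty)$. The \emph{bump} at time $t_0$, position $y$ and scale $\varrho$ is
\[
\psi(t,x)=\varrho^{-4}\zeta\big((t-t_0)/\varrho^4\big)\,\chi\big(d(x,y)/\varrho\big).
\]
For $h\in\mathcal H$, let $\theta[h]$ solve $(\partial_t+v\cdot\nabla-\nu\Delta)\theta[h]=\tilde Qh$ with zero initial data.

\begin{lemma}\label{lem:control}
For each bump $\psi$ supported in the block, of scale $\varrho\le\delta$, there is a $\Gc$-measurable $h\in\mathcal H$ such that
\[
|h|\le K^2\varrho^{-\bar\alpha},\qquad \theta[h]=\psi-\int\psi\dee x+r,\qquad \norm r_{L^\infty([0,S]\times\T^2)}\le\varrho^P .
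\]
\end{lemma}

\begin{proof}
Let $v^N$ be the projection of $v$ onto frequencies at most $N=K\varrho^{-P-6}$. Define $h$ by
\[
\tilde Qh=(\partial_t+v^N\cdot\nabla-\nu\Delta)\Big(\psi-\int\psi\dee x\Big).
\]
The right side has mean zero. We have $\norm{v^N}_{L^2H^\alpha}\lesssim N^{1/(P+6)}K\le K^2/\varrho$. Since $H^\alpha$ is an algebra, Assumption \ref{a:noise} gives $|h|\lesssim K^2\varrho^{-\alpha-8}$.

The remainder $r$ solves the advection-diffusion equation with source $(v^N-v)\cdot\nabla\psi$. By the maximum principle and the bound $\norm{v-v^N}_{L^\infty}\lesssim N^{-1}\norm v_{H^3}$, we get $|r|\lesssim N^{-1}K\varrho^{-5}=\varrho^{P+1}$. The spare powers of $\varrho$ absorb the constants.
\end{proof}

Consider a finite $\Gc$-measurable family of bumps $\psi_p$, with scales $\varrho_p\le\delta$, controls $h_p$, remainders $r_p$ and amplitudes $a_p>0$. Put $\tilde h_p=a_ph_p/k$, and suppose that
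\begin{equation}\label{eq:budget}
\sum_p|\tilde h_p|^2\le1 .
\end{equation}
The Gram matrix $\Sigma$ of the $\tilde h_p$ then satisfies $\Sigma\le\mathrm{Id}$. Enlarge the probability space by an independent standard Gaussian vector $g''$, and set
\[
g=\big(\dot\beta(\tilde h_p)\big)_p+(\mathrm{Id}-\Sigma)^{1/2}g''.
\]
Given $\Gc$, the vector $g$ is standard Gaussian. It is uncorrelated with $\dot\beta-\sum g_p\tilde h_p$, and hence independent of it. Therefore
\begin{equation}\label{eq:split}
k\theta=k\theta'+\sum_pg_pa_p\theta[h_p],
\end{equation}
where $\theta'$ is independent of $g$ given $\Gc$. We write $\E_g$ for the expectation over $g$ alone. Since $\theta'=\E_g\theta$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\E\Big[\sup_{[0,S]}\norm{\theta'}_{C^1}^q\,\Big|\,\Gc\Big]\le\E[\Nc^q\,|\,\Gc],\qquad q\ge1 .
\end{equation}

Let $t\le S$ be a time by which all the bumps have ended. For a path $X$, define
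\begin{gather*}
Z_p(X)=\int_0^t\psi_p(s,X_s)\dee s\in[0,1],\qquad Y_p(X)=a_p\Big(Z_p(X)+\int_0^tr_p(s,X_s)\dee s\Big),\\
\Ac(X)=e^{-ik\int_0^t\theta'_s(X_s)\dee s}\,M_{0,t}(X)f(X_0).
\end{gather*}
The spatial means of the bumps only multiply $b_t$ by a constant of modulus one. By \eqref{eq:FK} and \eqref{eq:split}, $b_t$ therefore has the same norm as
\[
\tilde b=\mm\big[e^{-ig\cdot Y}\Ac\,\big|\,X_t=\cdot\,\big].
\]
Given $\Gc$ and $\theta'$, the function $F=e^{-I_{0,t}}\tilde b$ has the form \eqref{eq:F}, with $\pi_0=|f(X_0)|^2\mm$ and $U=D_{0,t}$.

\subsection{Chaos coefficients}

Let $n\ge1$ be a $\Gc$-measurable bound for $\sup_{[0,t]}\norm v_{C^2}$. Our families will always contain the \emph{initial bump} $\psi_0$. It sits at time $0$ and position $x_0$, and its scale and amplitude are
\begin{equation}\label{eq:a0}
\delta_0=\kappa e^{-\rho}/n,\qquad a_0=\kappa\,\delta_0^{\bar\alpha}K^{-2}.
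\end{equation}
It contributes at most $\kappa^2$ to \eqref{eq:budget}. By the choice of $\delta_0$,
\begin{equation}\label{eq:fconst}
|f(x)-f(x_0)|\le4\kappa|f(x_0)|\qquad\text{if }d(x,x_0)\le4\delta_0 .
\end{equation}

Call a path \emph{quiet} if its Brownian motion satisfies
\[
\sup_{[0,S]}|w|\le\kappa^{-1/10},\qquad \sqrt{2\kappa}\sup_{[0,\delta_0^4]}|w|\le\delta_0/2 .
\]
These conditions are independent of $X_0$. They fail with probability at most $C\exp(-\kappa^{-1/5}/4T)$ and $C\exp(-\delta_0^{-2})$, respectively.

If a path moves by at most $\varrho$ during the lifetime of a bump with parameters $(t_0,y,\varrho)$, then
\begin{equation}\label{eq:sandwich}
\mathbf 1\{d(X_{t_0},y)\le\varrho\}\le Z(X)\le\mathbf 1\{d(X_{t_0},y)\le4\varrho\}.
\end{equation}
For quiet paths this applies to $\psi_0$. When $n\le G$, it also applies to every bump of scale $\delta$.

\begin{lemma}\label{lem:coef}
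Let $\mathcal S$ be a set of at most $m$ indices of the family, including $0$. For every finite Borel partition $\mathcal C$ of $\T^2$,
\[
\Big\|\E_g\Big[\tilde b\prod_{p\in\mathcal S}\frac{g_p}{a_p}\Big]\Big\|\ge\sum_{E\in\mathcal C}\Big|\int_{\{\text{\rm quiet},\ X_t\in E\}}e^{-|Y|^2/2}\prod_{p\in\mathcal S}Z_p\ \Ac\dee\mm\Big|-\delta_0^2\delta^{3m}e^{I_{0,t}}|f(x_0)| .
\]
\end{lemma}

\begin{proof}
We have $\E_g\big[e^{-ig\cdot Y}\prod_{\mathcal S}g_p\big]=e^{-|Y|^2/2}\prod_{\mathcal S}(-iY_p)$. The $L^2$ norm of a function is at least the sum of the moduli of its integrals over the cells $E$. This proves the inequality without an error term, but with $Y_p/a_p$ in place of $Z_p$ and with all paths included.

It remains to estimate the effect of these two changes, using $|\Ac|\le e^{I_{0,t}}|f(x_0)|$. Each $X_s$ is uniform, so $\int Z_0\dee\mm\lesssim\delta_0^2$. Since $\delta_0\le\delta$,
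\[
\int\Big|\prod_{\mathcal S}\frac{Y_p}{a_p}-\prod_{\mathcal S}Z_p\Big|\dee\mm\le C_mT\big(\delta_0^P+\delta_0^2\delta^P\big)\le\tfrac12\delta_0^2\delta^{3m}.
\]
A path with $Z_0>0$ that is not quiet either violates the second quietness condition, or starts within $4\delta_0$ of $x_0$ and violates the first. Such paths have measure at most $\frac12\delta_0^2\delta^{3m}$.
\end{proof}

\section{The drift condition: proof of Proposition \ref{prop:drift}}

\subsection{Short time intervals}

We begin with intervals so short that all paths leaving $x_0$ stay together.

\begin{lemma}\label{lem:short}
Let $n\ge1$ and $\tau\in[1/n,L]$ be $\Gc$-measurable. Suppose that
\[
n\tau\le G^2,\qquad e^{I_{0,\tau}}\le G,\qquad \sup_{[0,\tau]}\norm v_{C^2}\le n .
\]
Form the splitting \eqref{eq:split} with the initial bump alone. If $\sup_{[0,\tau]}\norm{\theta'}_{C^1}\le n$, then
\[
(\E_gD_{0,\tau}^2)^{1/2}\le C(\ell+\rho+\log n+\log K).
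\]
\end{lemma}

\begin{proof}
Let $X,X'$ be quiet paths starting within $4\delta_0$ of $x_0$. By Gr\"onwall's inequality, they stay within $G(8\delta_0+6\kappa^{2/5})\le\kappa^{1/3}$ of each other on $[0,\tau]$. Their phases in $\Ac$ differ by at most $kn\tau\kappa^{1/3}\le\kappa^{1/5}$. By Duhamel's formula, their matrices $M_{0,\tau}$ differ by at most $Gn\tau\kappa^{1/3}\le\kappa^{1/4}$. These matrices and their inverses are bounded by $G$. Together with \eqref{eq:fconst}, this gives
\[
|\Ac(X')-\Ac(X)|\le\tfrac12|\Ac(X)|,\qquad |\Ac(X)|\ge|f(x_0)|/(2G).
\]
Now apply Lemma \ref{lem:coef} with $\mathcal S=\{0\}$ and the trivial partition. The weight $e^{-|Y|^2/2}Z_0$ is nonnegative, and its integral over quiet paths is $\gtrsim\delta_0^2$. Hence
\[
(\E_g\norm F^2)^{1/2}\gtrsim a_0\delta_0^2G^{-2}.
\]
For small $\kappa$, the left side is therefore at least $(2a_0)^2$. Since $|Y|\le2a_0$, Lemma \ref{lem:gauss}(b) with $N=2$ gives $(\E_gD_{0,\tau}^2)^{1/2}\le2\log(1/a_0)+C$. The claim follows from \eqref{eq:a0}.
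\end{proof}

\subsection{A bound valid for every flow}

The next estimate is weak in $\kappa$, and we will use it only on very unlikely events. What matters is that it is linear in $\rho$.

\begin{lemma}\label{lem:crude}
On any block $[0,S]$, with $\bar n=8\,\E[\Nc\,|\,\Gc]$, we have
\[
\E[D_{0,S}^2\,|\,\Gc]^{1/2}\le\kappa^{-1}e^{2I_{0,S}}\,\bar n^2\,(1+\rho+\log K).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:short} with $n=\bar n$ and $\tau=1/\bar n$. By Markov's inequality and \eqref{eq:jensen}, each of the events $\{\Nc>\bar n\}$ and $\{\sup\norm{\theta'}_{C^1}>\bar n\}$ has conditional probability at most $1/8$. So, with conditional probability at least $1/2$, we have both $\Nc\le\bar n$ and $D_{0,\tau}\le C(\ell+\rho+\log\bar n+\log K)$. On this event \eqref{eq:Dpath} gives
\[
D_{0,S}\le t_0:=CS^2e^{2I_{0,S}}k^2\bar n^2(1+\rho+\log K).
\]

Now regard $b_S$ as a function of all the vertical noise on the block. Let $\mathcal T_{s,t}$ be the solution operator of $\partial_t+v\cdot\nabla-\nu\Delta$. The random part of the phase in \eqref{eq:FK} is $\dot\beta(Y)$, where
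\[
Y_j(s)=k\tilde q_j\int_s^S(\mathcal T_{s,t}\tilde e_j)(X_t)\dee t .
\]
The maximum principle gives $|Y|^2\lesssim k^2S^3$. Thus $e^{-I_{0,S}}b_S$ has the form \eqref{eq:F}. Lemma \ref{lem:gauss}(a), with $p=1/2$ and $\Upsilon$ an absolute constant, gives $\E[D_{0,S}^2\,|\,\Gc]^{1/2}\lesssim t_0+k^2S^3$. This proves the claim, because $k^2\le4\kappa^{-1/5}$ and $S\le m\ell$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{prop:drift}]
Consider the block $[iL,(i+1)L]$. Write $D_i$ and $I_i$ for its deficit and maximal stretching, and put $x_i=\norm{\rho_{iL}}_{L^4(\Omega)}$.

On the event that $e^{I_i}\le G$ and $\sup\norm v_{C^2}\le G$, form the splitting of Lemma \ref{lem:short} with $n=G$ and $\tau=L$. Let $\mathcal E$ be the part of this event on which also $\sup\norm{\theta'}_{C^1}\le G$. By \eqref{eq:Itail}, \eqref{eq:NK} and \eqref{eq:jensen}, eventually $\PP(\mathcal E^c)\le\kappa^{16}$.

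We use Lemma \ref{lem:short} on $\mathcal E$, and Lemma \ref{lem:crude} with Cauchy--Schwarz on $\mathcal E^c$. This gives
\begin{gather*}
\E[D_i\,|\,\Gc]\le C(\ell+\rho+\log K)+\varpi\,(1+\rho+\log K),\\
\varpi:=\PP(\mathcal E^c\,|\,\Gc)^{1/2}\kappa^{-1}e^{2I_i}\bar n^2 .
\end{gather*}
By H\"older's inequality, \eqref{eq:Itail} and \eqref{eq:NK}, eventually
\[
\norm\varpi_{L^4(\Omega)}\le\kappa^{-1}\,\PP(\mathcal E^c)^{1/8}\norm{e^{2I_i}}_{L^{16}(\Omega)}\norm{\bar n^2}_{L^{16}(\Omega)}\le1 .
\]
Hence, eventually,
\begin{equation}\label{eq:Di}
\norm{\E[D_i\,|\,\Gc]}_{L^2(\Omega)}\le C(\ell+x_i).
\end{equation}

Next, the function $s\mapsto\log^4(e^3+s)$ is concave on $[0,\infty)$, and eventually $\norm{I_i}_{L^4(\Omega)}\le CL$. So \eqref{eq:rhopath} and \eqref{eq:Di} give the drift inequality
\[
x_{i+1}\le C\ell+C\log(e^3+\E D_i)\le\tfrac12x_i+C\ell .
\]
For the finitely many earlier blocks, the same estimates hold with larger but finite constants. Since $x_0<\infty$, all the $x_i$ and $\E D_i$ are finite, and $\limsup x_i\le C\ell$. Together with \eqref{eq:Di}, this proves the proposition.
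\end{proof}

\section{The two-point estimate: proof of Proposition \ref{prop:block}}\label{sec:block}

We now work on a block $[0,T]$, and take $n=G$ in \eqref{eq:a0}. ``Regular'' will mean regular for $e=f(x_0)/|f(x_0)|$. Let $\Oc\in\Gc$ be the event that the following three conditions hold:
\begin{itemize}
\item[(O1)] $e^{I_{iL,(i+1)L}}\le G$ for $0\le i<m$, $\ \sup_{[0,T]}\norm v_{C^2}\le G$, and $K\le G$;
\item[(O2)] $\rho\le\ell/\eps$;
\item[(O3)] at least half, in $\mm$-measure, of the paths starting within $\delta_0$ of $x_0$ are regular.
\end{itemize}
The quantities $x_0$, $e$ and $\delta_0$ depend only on the noise before the block. So Lemma \ref{lem:regular} and Markov's inequality control (O3). For (O1) we use \eqref{eq:Itail} and \eqref{eq:NK}, and for (O2) we use Proposition \ref{prop:drift}. Altogether, eventually
\begin{equation}\label{eq:PO}
\PP(\Oc^c)\le C\eps^2 .
\end{equation}

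Fix a maximal $\delta$-separated set $\Gamma\subset\T^2$. On $\Oc$ we use the following family of bumps. It contains $\psi_0$ and, for each $1\le i<m$ and $y\in\Gamma$, the bump $\psi_{i,y}$ at time $iL$, position $y$ and scale $\delta$, with amplitude $e^{-\eps L}$. Condition \eqref{eq:budget} holds, because its left side is at most
\[
\kappa^2+Cm\,\delta^{-2}k^{-2}G^4\delta^{-2\bar\alpha}\le Cm\,\kappa^{1/20}.
\]
The bumps at each time have bounded overlap, so $\sum_yZ_{i,y}\le C$. Therefore, for every path,
\begin{equation}\label{eq:Ysmall}
|Y|\le2a_0+C_me^{-\eps L}\le e^{-\eps L/2}.
\end{equation}
Let $\Oc'=\Oc\cap\{\sup_{[0,T]}\norm{\theta'}_{C^1}\le G\}$. The next three lemmas are stated on $\Oc'$.

\subsection{Pairs of trajectories near the diagonal}

Let $X,X'$ be quiet paths, and let $M_i$ be the matrices of $X$. Let $z_i\in\R^2$ be the shortest displacement from $X_{iL}$ to $X'_{iL}$. If $|z_i|\le8\delta$, then Gr\"onwall's inequality gives
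\begin{equation}\label{eq:gron}
\sup_{[iL,(i+1)L]}d(X_t,X'_t)\le G\big(|z_i|+6\kappa^{2/5}\big).
\end{equation}
Expanding $v$ to first order around $X$ and using Duhamel's formula, we then get
\begin{equation}\label{eq:lin}
|z_{i+1}-M_iz_i|\le G^4L\big(|z_i|+6\kappa^{2/5}\big)^2+6G\kappa^{2/5}\le\delta^{1/2}|z_i|+7G\kappa^{2/5}.
\end{equation}

\begin{lemma}[No cancellation]\label{lem:coherent}
Let $X,X'$ be quiet paths starting within $4\delta_0$ of $x_0$, with $X$ regular. Suppose that $|z_i|\le8\delta$ for $0<i<m$, and that $|z_m|\le\kappa$. Then
\[
|\Ac(X')-\Ac(X)|\le\tfrac12|\Ac(X)|,\qquad |\Ac(X)|\ge\tfrac12e^{(\lambda_1-\eps)T}|f(x_0)| .
\]
\end{lemma}

\begin{proof}
For $A\in SL_2(\R)$ and a unit vector $z$, we have $|A^\top z^\perp|=|A^{-1}z|$. Inserting $\mathrm{Id}=z\otimes z+z^\perp\otimes z^\perp$ between the two factors, we obtain
\[
|M_iM_{i-1}|\le|M_iz|\,|M_{i-1}|+|M_i|\,|M_{i-1}^{-1}z| .
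\]
Regularity gives $|M_i|,|M_{i-1}|\le e^{1.1\lambda_1L}$, and also
\[
|M_iM_{i-1}|\ge e^{(\lambda_1-\eps)T-(m-2)(\lambda_1+\eps)L}\ge e^{1.9\lambda_1L}.
\]
Hence, for all $z\in\R^2$ and $0<i<m$,
\begin{equation}\label{eq:expansive}
\max\big(|M_iz|,|M_{i-1}^{-1}z|\big)\ge4|z| .
\end{equation}

Let $z_*=\max_i|z_i|$. If the maximum is attained at $i=0$ or $i=m$, then $z_*\le8\kappa$. Otherwise, apply \eqref{eq:expansive} to $z_i$ at a maximizing index. By \eqref{eq:lin} and $|M_{i-1}^{-1}|\le G$,
\[
4z_*\le z_*+G\big(\delta^{1/2}z_*+7G\kappa^{2/5}\big)\le2z_*+7G^2\kappa^{2/5}.
\]
In both cases, \eqref{eq:gron} gives $d(X_t,X'_t)\le\kappa^{1/3}$ on all of $[0,T]$.

Consequently the two phases in $\Ac$ differ by at most $kTG\kappa^{1/3}\le\kappa^{1/5}$. Also $|M_i(X')-M_i|\le\kappa^{1/4}$ for each $i$. Telescoping the product and using \eqref{eq:fconst}, we find that both $\Ac(X)$ and $\Ac(X')$ lie within
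\[
C_m\kappa^{1/5}e^{(\lambda_1+\eps)T}|f(x_0)|
\]
of the vector $e^{-ik\int\theta'(X)}M_{0,T}(X)f(x_0)$. This vector has length at least $e^{(\lambda_1-\eps)T}|f(x_0)|$. Since $e^{2\eps T}\le\kappa^{-1/10}$, the lemma follows.
\end{proof}

Let $\Rc$ be the set of quiet regular paths starting within $\delta_0$ of $x_0$. By (O3), $\mm(\Rc)\gtrsim\delta_0^2$. The \emph{itinerary} of a path is $\ybf=(y_1,\dots,y_{m-1})$, where $y_i$ is a point of $\Gamma$ nearest to $X_{iL}$, with ties broken in a fixed order. Let $\mathcal Y$ be the set of itineraries of paths in $\Rc$. We count them by the covering argument behind the Margulis--Ruelle inequality \cite{Ruelle78}.

\begin{lemma}\label{lem:count}
We have $\#\mathcal Y\le C^me^{(\lambda_1+\eps)T}$.
\end{lemma}

\begin{proof}
Put $y_0=x_0$. Fix $y_i$ and one path $X\in\Rc$ with $d(X_{iL},y_i)\le\delta$. For any other such path, \eqref{eq:lin} shows that $y_{i+1}$ lies within $2\delta$ of the ellipse $X_{(i+1)L}+M_iB(0,2\delta)$. Since $\det M_i=1$, the semi-axes of this ellipse are at most $2\delta e^{(\lambda_1+\eps)L}$ and $2\delta$. As $\Gamma$ is $\delta$-separated, there are at most $Ce^{(\lambda_1+\eps)L}$ choices for $y_{i+1}$.
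\end{proof}

\subsection{The second moment}

\begin{lemma}\label{lem:second}
We have $\E_g\log\norm{b_T}\ge\big(\tfrac12\lambda_1-3\eps\big)T-C(\ell+\rho)$.
\end{lemma}

\begin{proof}
For $\ybf\in\mathcal Y$, set
\[
b^\ybf=\E_g\big[\tilde b\,g_0\,g_{1,y_1}\cdots g_{m-1,y_{m-1}}\big],\qquad \bar a=a_0e^{-\eps(m-1)L}.
\]
We apply Lemma \ref{lem:coef} with a partition into cells of diameter at most $\kappa$. Let $\Rc_{\ybf,E}$ be the set of paths in $\Rc$ that have itinerary $\ybf$ and end in the cell $E$.

Suppose that $\Rc_{\ybf,E}$ contains a path $X$. By \eqref{eq:sandwich}, every quiet path $X'$ that ends in $E$ and has $Z_0\prod_iZ_{i,y_i}>0$ satisfies the hypotheses of Lemma \ref{lem:coherent}. On $\Rc_{\ybf,E}$ this product equals one. Also $e^{-|Y|^2/2}\ge\frac12$ by \eqref{eq:Ysmall}. So the term of the cell $E$ in Lemma \ref{lem:coef} is at least
\[
\tfrac18e^{(\lambda_1-\eps)T}|f(x_0)|\,\mm(\Rc_{\ybf,E}).
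\]
Now sum over $E$ and $\ybf$. Since $\#\mathcal Y\le(C\delta^{-2})^m$ and $e^{I_{0,T}}\le G^m$, the error terms add up to at most $(CG\delta)^m\delta_0^2|f(x_0)|$, which is negligible. Thus
\[
\sum_{\ybf\in\mathcal Y}\norm{b^\ybf}\gtrsim\bar a\,\delta_0^2\,e^{(\lambda_1-\eps)T}.
\]

The monomials in $g$ attached to distinct itineraries are orthonormal. By Bessel's inequality, Cauchy--Schwarz and Lemma \ref{lem:count},
\[
\big(\E_g\norm{b_T}^2\big)^{1/2}\ge(\#\mathcal Y)^{-1/2}\sum_{\ybf\in\mathcal Y}\norm{b^\ybf}\ge C_m^{-1}a_0\delta_0^2\,e^{(\lambda_1/2-3\eps)T}.
\]
By \eqref{eq:a0} and (O1), $\log(1/(a_0\delta_0^2))\le C(\ell+\rho)$, with $C$ independent of $m$.

Finally, we apply Lemma \ref{lem:gauss}(b) to $F=e^{-I_{0,T}}\tilde b$, with $a=e^{-\eps L/2}=\kappa^{\eps c_*/2}$. By (O1) and (O2), the last display gives $(\E_g\norm F^2)^{1/2}\ge a^N$ for some $N$ that depends on $m$ but not on $\kappa$. Hence
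\[
\E_g\log\norm{b_T}\ge\tfrac12\log\E_g\norm{b_T}^2-C_m .
\]
For small $\kappa$, the constants depending on $m$ are at most $\ell$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{prop:block}]
Integrability follows from Propositions \ref{prop:drift} and \ref{prop:mom}. Consider a late block $[jT,(j+1)T]$, shifted and normalized as above. We split $\E\log\norm{b_T}$ over three events. Outside $\Oc'$ we use $\log\norm{b_T}\ge-D_{0,T}$.

\emph{The event $\Oc^c$.} It belongs to $\Gc_{iL}$ for every $0\le i<m$. By additivity of $D$, Proposition \ref{prop:drift} and \eqref{eq:PO},
\[
\E[\mathbf 1_{\Oc^c}D_{0,T}]=\sum_{i<m}\E\Big[\mathbf 1_{\Oc^c}\,\E[D_{iL,(i+1)L}\,|\,\Gc_{iL}]\Big]\le Cm\ell\,\PP(\Oc^c)^{1/2}\le C\eps T .
\]

\emph{The event $\Oc\setminus\Oc'$.} By \eqref{eq:NK} and \eqref{eq:jensen}, its probability is at most $(C_qT/G)^q$ for any fixed $q$. Lemma \ref{lem:crude} and Cauchy--Schwarz give
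\[
\E[\mathbf 1_{\Oc\setminus\Oc'}D_{0,T}]\le\PP(\Oc\setminus\Oc')^{1/2}\,\kappa^{-1}G^{2m}\norm{\bar n^2(1+\rho+\log K)}_{L^2(\Omega)} .
\]
This is at most one if $q$ is large depending on $m$.

\emph{The event $\Oc'$.} It is determined by $\Gc$ and $\theta'$, and has probability at least $1-C\eps^2$. By Lemma \ref{lem:second} and Proposition \ref{prop:drift},
\[
\E[\mathbf 1_{\Oc'}\log\norm{b_T}]\ge\big(\tfrac12\lambda_1-C\eps\big)T-C\ell .
\]

Since $\eps\le1/m$ and $\ell=T/(c_*m)$, adding the three estimates proves the proposition.
\end{proof}

\section{Almost-sure growth: proof of Theorem \ref{thm:main}}

Given $\eta>0$, choose $m$ so that $c:=\lambda_1/2-C/m\ge\lambda_1/2-\eta/2$, where $C$ is the constant of Proposition \ref{prop:block}. Take $\kappa$ small enough that this proposition applies and that $\kappa k^2\le\eta/2$.

The time-one solution operator of \eqref{eq:b} is compact on $L^2$ and has norm at most $e^{I_{0,1}}$. It generates a cocycle over the shift on noise paths and initial velocities, which preserves $\PP\times\mu$. For a compact cocycle on a Hilbert space whose norm is $\log^+$-integrable, Ruelle's multiplicative ergodic theorem \cite{Ruelle82} states that almost surely every vector has an exponential growth rate in $[-\infty,\infty)$. Hence there is a set $\Xbf_0\subset\Xbf$ with $\mu(\Xbf_0)=1$ such that, for $u_0\in\Xbf_0$ and every $b_0\neq0$, the limit
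\[
\gamma=\lim_{t\to\infty}\frac1t\log\norm{b_t}
\]
exists almost surely. To pass from integer to real times, we have used $\norm{b_t}\le e^{I_{s,t}}\norm{b_s}$ and the fact that $I_{j,j+1}/j\to0$ almost surely.

Let $u_0\in\Xbf_0$ and $b_0\in C^1\setminus\{0\}$. The random variables $(jT)^{-1}\log(\norm{b_{jT}}/\norm{b_0})$ are bounded above by $I_{0,jT}/(jT)$, which is bounded in $L^2(\Omega)$. By Fatou's lemma and Proposition \ref{prop:block},
\begin{equation}\label{eq:Egamma}
\E\gamma\ge\limsup_{j\to\infty}\frac1{jT}\,\E\log\norm{b_{jT}}\ge c .
\end{equation}

Now let $b_0\in L^2\setminus\{0\}$. By stationarity, for $\mu$-almost every $u_0$ we have $u_j\in\Xbf_0$ for all integers $j\ge0$, almost surely. By Lemma \ref{lem:path}, $b_j\in C^1\setminus\{0\}$ for $j\ge1$. The rate $\gamma$ is unchanged if we restart the evolution at time $j$. So the Markov property and \eqref{eq:Egamma} give
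\[
\E[\gamma\,|\,\mathcal F_j]\ge c\qquad\text{for all }j\ge1 .
\]
The positive part of $\gamma$ is integrable, so $\gamma$ is integrable. The martingale convergence theorem now gives $\gamma\ge c$ almost surely.

Finally, $\norm{B_t}_{L^2}\ge e^{-\kappa k^2t}\norm{b_t}$. Therefore, with probability one,
\[
\liminf_{t\to\infty}\frac1t\log\norm{B_t}_{L^2}\ge c-\kappa k^2\ge\frac{\lambda_1}2-\eta .
\]
This proves Theorem \ref{thm:main}. The field in Corollary \ref{cor} has $\hat B_0(\cdot,k)\not\equiv0$ for every $k\ge1$, so the corollary follows. \qed

\end{document}
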